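\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\title{The Thomson problem between the simplex and the cross-polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all minimizers of the logarithmic energy, the Coulomb energy, and every Riesz $s$-energy with $0\le s\le2$, for $d<N\le 2d$ points on the unit sphere of $\R^d$, in every dimension. For $s<2$ the unique minimizer consists of $N-d$ mutually orthogonal regular simplices of sizes as equal as possible. At $s=2$ all choices of sizes tie, and just beyond $2$ the most unequal choice is optimal. For every $s>-2$ we solve the problem when $N\le(1+\delta_s)d$. These results prove a conjecture of Dragnev and Musin for global minimizers. We also show that the conjecture is false for local minimizers. A special case is a computer-free solution of the five-electron Thomson problem.
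\end{abstract}

\section{Introduction}

For $X=(x_1,\dots,x_N)\in(\Sp^{d-1})^N$ and $s>-2$ let
\[
E_s(X)=\operatorname{sgn}(s)\sum_{i\ne j}|x_i-x_j|^{-s}\quad(s\neq0),\qquad
E_0(X)=-\sum_{i\ne j}\log|x_i-x_j| .
\]
Minimizing $E_s$ is Thomson's problem for $s=1$, Whyte's problem for $s=0$, and the sum-of-distances problem for $s=-1$. Uniqueness always means uniqueness up to orthogonal maps and relabelling. Throughout,
\[
N=d+k,\qquad 1\le k\le d,\qquad d\ge2 .
\]
A \emph{simplex sum} is a union of $k$ regular simplices, centered at the origin and spanning mutually orthogonal subspaces, with $n_1,\dots,n_k\ge2$ vertices, where $\sum n_l=N$. It is \emph{balanced} if the $n_l$ differ by at most one. It is \emph{lopsided} if they are $2,\dots,2,N-2k+2$.

\subsection*{Previous results}

The simplex ($k=1$) and the cross-polytope ($k=d$) are optimal for all $s>-2$ \cite{Y,KY,CK}. Strictly between them there is no universally optimal configuration \cite[Proposition 1.4]{CK}. To our knowledge, only the following cases with $1<k<d$ had been solved.
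\begin{itemize}
\item \emph{$k=2$ and $s=0$.} The balanced sum is optimal. This is due to Dragnev, Legg and Townsend \cite{DLT} for $d=3$, to Dragnev \cite{D} for $d=4,5$, and to Dragnev and Musin \cite{DM} for all $d$.
\item \emph{Five points on $\Sp^2$.} The triangular bipyramid is optimal for $s=-1$ (Hou and Shao \cite{HS}), for $s=1,2$ (Schwartz \cite{S1}), and for all $s>-2$ up to a phase transition at $15.048\ldots$ (Schwartz \cite{S2}). These proofs are computer-assisted.
\end{itemize}
The recent solutions for further small $N$ on $\Sp^2$ are also computer-assisted; see \cite{KLT,XWX} and the references there.

Kuperberg \cite{K} showed that best packings in our range split into orthogonal pieces. Within that class, Musin \cite{M} showed that the energy minimizers are simplex sums. For a cross-entropy loss, again within that class, Alcala et al.\ \cite{A} found that the preferred sizes change with the temperature.

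Dragnev and Musin \cite[Section 6]{DM} conjectured that for $2\le k\le d$ all local minima of $E_0$ are simplex sums. They also posed the Riesz problem for $d+2$ points, noting that it was open even for $d=4$, $s=2$. They expected the balanced sum to be optimal up to some transition value $s_*(d)$.

\subsection*{New results}

\begin{theorem}\label{main}
Let $d<N\le 2d$.
\begin{enumerate}
\item[(a)] For $0\le s<2$, the balanced simplex sum is the unique minimizer of $E_s$.
\item[(b)] The minimum of $E_2$ is $\frac12\bigl(N(N-1)-d\bigr)$. The minimizers are exactly the simplex sums.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{large}
Let $s>2$. The lopsided sum has smaller energy than every other simplex sum. There are constants $\varepsilon(d)>0$ and $L(s)$ such that it is the unique minimizer of $E_s$ whenever
\[
\text{\rm(a)}\ \ s<2+\varepsilon(d),\qquad\text{or}\qquad \text{\rm(b)}\ \ N\ge L(s)\,k .
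\]
On the other hand, for each $s>2$ and all large $d$, no simplex sum is optimal for $N=2d-1$.
\end{theorem}

So for $d+2\le N\le2d-2$ the minimizer jumps at exactly $s=2$. In particular $s_*(d)=2$ for every $d\ge4$.

\begin{theorem}\label{neg}
Let $-2<s<0$. The balanced sum is the unique minimizer of $E_s$ if $k$ divides $N$, or if $N\ge5k$, or if $s\ge-1$ and $N\ge3k$.
\end{theorem}

Together these theorems solve the problem for every $s>-2$ when $d<N\le(1+\delta_s)d$, for some $\delta_s>0$. We do not settle the remaining cases with $s<0$ or $s>2$.

Theorem \ref{main} proves the Dragnev--Musin conjecture for global minima. For local minima it fails.

\begin{theorem}\label{spur}
Let $k=2668$ and $N=2^\nu$ with $\nu$ sufficiently large. Then $E_0$ has a local minimum on $(\Sp^{N-k-1})^N$ that is not a simplex sum.
\end{theorem}

\subsection*{Method}

As in linear programming bounds \cite{Y,CK}, we bound the potential from below and then use positive definiteness. The difference is that each pair of points gets its own tangent line. The line is read off from the orthogonal projection $Q$ onto the linear dependencies of $X$, that is, from the Gale dual of $X$. This was suggested by the low-rank matrix that Dragnev and Musin attach to a critical point. The result is a lower bound that depends only on $Q$ (Section \ref{sdual}). An inequality for projections then accounts for the integrality of the simplex sizes (Section \ref{sround}).

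\section{Preliminaries}

Put $p=s/2>-1$ and $G_{ij}=x_i\cdot x_j$. For $p\ge0$ we may assume the points are distinct. Let
\[
H(t)=\frac{(1-t)^{-p}-1-pt}{p(p+1)}\quad(p\ne0),\qquad H(t)=-\log(1-t)-t\quad(p=0).
\]
Then $H(0)=H'(0)=0$ and $H''(t)=(1-t)^{-p-2}>0$. Since $\sum_{i\ne j}G_{ij}=|\sum x_i|^2-N$, the quantity
\[
\cE(X)=\frac1{p+1}\Bigl|\sum_i x_i\Bigr|^2+\sum_{i\ne j}H(G_{ij})
\]
is an increasing affine function of $E_s(X)$. We minimize $\cE$.

For $x<1$ define
\[
g(x)=x\int_0^1(1-u)(1-xu)^{p-1}\,du,\qquad \lambda(x)=1-p\,g(x).
\]
Taylor's formula gives $p(p+1)\,xg(x)=(1-x)^{p+1}-1+(p+1)x$. Hence (by continuity when $p=0$)
\begin{equation}\label{Hg}
H\Bigl(\frac{-x}{1-x}\Bigr)=\frac{xg(x)}{1-x},\qquad
-H'\Bigl(\frac{-x}{1-x}\Bigr)=x\lambda(x)=\frac{1-(1-x)^{p+1}}{p+1}.
\end{equation}
Write $(1-x)^{p-1}=\sum_{r\ge0}c_rx^r$, so that $c_r=\prod_{l=1}^r(1-p/l)$. For $|x|<1$,
\begin{equation}\label{series}
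g(x)=\sum_{r\ge0}\frac{c_r\,x^{r+1}}{(r+1)(r+2)},\qquad
g'(x)=\sum_{r\ge0}\frac{c_r\,x^r}{r+2}=\int_0^1u(1-xu)^{p-1}du .
\end{equation}
Thus $g''$ has the sign of $1-p$. If $p<1$, all $c_r$ are positive, so $g''$ is positive and increasing on $[0,1)$.

By \eqref{Hg}, a simplex sum has energy
\begin{equation}\label{C}
\cE=\sum_{l=1}^k C(n_l),\qquad C(n)=n\,g(1/n)=\int_0^1(1-u)(1-u/n)^{p-1}du .
\end{equation}
Since $C''(n)=n^{-3}g''(1/n)$, the function $C$ is strictly convex for $p<1$ and strictly concave for $p>1$. So the unique best simplex sum is the balanced one for $s<2$ and the lopsided one for $s>2$.

\paragraph{The dual configuration.}
The matrix $G$ has rank at most $d$. Let $Q$ be the orthogonal projection of $\R^N$ onto a $k$-dimensional subspace of $\ker G$. Write $Q_{ij}=v_i\cdot v_j$, where $v_i\in\R^k$ and $\sum v_iv_i^T=I$, and put $q_i=Q_{ii}$. Then
\begin{equation}\label{Q}
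\sum_jQ_{ij}G_{ij}=0,\qquad \sum_jQ_{ij}^2=q_i,\qquad \sum_iq_i=k,\qquad Q_{ij}^2\le q_iq_j .
\end{equation}
Also $q_i<1$, since otherwise the $i$th basis vector would lie in $\ker G$. For every integer $r\geq0$ we have the Schur product inequality
\begin{equation}\label{schur}
\sum_{i,j}Q_{ij}^r\,G_{ij}=\Bigl|\sum_i v_i^{\otimes r}\otimes x_i\Bigr|^2\ge0 .
\end{equation}
Say that $Q$ \emph{splits} if the $v_i$ are nonzero and any two are parallel or orthogonal. In that case $\sum v_iv_i^T=I$ shows that there are exactly $k$ parallel classes and that the $q_i$ sum to $1$ on each. Each class then has at least two elements.

\section{The exponent $s=2$}

Let $K(t)=t^2/(1-t)$. For $t<1$ and any $x$,
\[
K(t)=\frac{(t+x-tx)^2}{1-t}-2tx+x^2(t-1).
\]
Put $t=G_{ij}$, $x=Q_{ij}$ and sum over $i\ne j$. By \eqref{Q}, the middle terms sum to $2k$ and the last terms sum to $\sum_{i,j}Q_{ij}^2G_{ij}-k$. Therefore
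\begin{equation}\label{id}
\sum_{i\ne j}K(G_{ij})=k+\sum_{i\ne j}\frac{(G_{ij}+Q_{ij}-G_{ij}Q_{ij})^2}{1-G_{ij}}+\sum_{i,j}Q_{ij}^2G_{ij}\ \ge\ k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Since $1/(1-t)=1+t+K(t)$,
\[
2E_2(X)=N(N-2)+\Bigl|\sum x_i\Bigr|^2+\sum_{i\ne j}K(G_{ij})\ \ge\ N(N-1)-d .
\]
Simplex sums give equality, because $n(n-1)K(-1/(n-1))=1$.

Conversely, suppose equality holds. Then $\sum x_i=0$, $\sum_{i,j}Q_{ij}^2G_{ij}=0$, and
\begin{equation}\label{eq2}
G_{ij}Q_{ij}=G_{ij}+Q_{ij}-\delta_{ij}\qquad\text{for all }i,j .
\end{equation}
Multiply \eqref{eq2} by $Q_{ij}^2$ and sum. By \eqref{schur} and \eqref{Q},
\[
0\le\sum_{i,j}Q_{ij}^3G_{ij}=\sum_{i,j}Q_{ij}^3-\sum_iq_i^2=-\frac12\sum_{i,j}Q_{ij}^2\,|v_i-v_j|^2 .
\]
So any two $v_i$ are equal or orthogonal. If $v_i=0$, then \eqref{eq2} makes $x_i$ orthogonal to all other points, contradicting $\sum x_j=0$. Thus $Q$ splits, and $Q_{ij}=1/n$ within a class of size $n$. By \eqref{eq2}, $G_{ij}=-1/(n-1)$ for distinct $i,j$ in such a class, and $G_{ij}=0$ between classes.
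\end{proof}

\section{A lower bound in terms of $Q$}\label{sdual}

In Sections \ref{sdual}--\ref{sproof} we assume $-1<p<1$. Let $w_{ij}=|Q_{ij}|/\sqrt{q_iq_j}\in[0,1]$, with $w_{ij}=0$ if $Q_{ij}=0$. For $A,B>0$ put
\[
\Delta(Q)=\frac12\sum_{i,j}Q_{ij}^2\,(A+Bq_j)\,q_j\,(1-w_{ij}^2)\ \ge0 .
\]
The diagonal terms vanish.

\begin{proposition}\label{dual}
Suppose that
\[
A\le\frac{c_1}3,\quad B\le\frac{c_2}2\quad\text{if }p\ge0;\qquad
A\le\frac{2+p}6,\quad B\le\frac{(2+p)(3-p)}{12}\quad\text{if }p<0 .
\]
Then
\[
\cE(X)\ge\sum_i g(q_i)+\Delta(Q).
\]
If equality holds, then all $Q_{ij}\ge0$, and for $i\ne j$ we have $G_{ij}=0$ when $Q_{ij}=0$, and $G_{ij}=-q/(1-q)$ when $Q_{ij}=q_i=q_j=q$.
\end{proposition}

\begin{proof}
Put $\alpha=p+1$. For $y<1/\alpha$, write the tangent line to $H$ of slope $-y$ as $-yt-\Phi(y)$. Thus
\begin{equation}\label{tan}
H(t)\ge-yt-\Phi(y),\qquad\text{with equality only if }H'(t)=-y .
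\end{equation}
Solving $H'(t)=-y$ gives $\Phi'(y)=-t=(1-\alpha y)^{-1/\alpha}-1$, and $\Phi(0)=0$. For $|x|<1$ we have
\begin{equation}\label{Phi}
\Phi(x\lambda(x))=x^2g'(x),\qquad x\lambda(x)=g(x)+x(1-x)g'(x).
\end{equation}
Indeed, both sides of the first identity vanish at $0$ and have derivative $x(1-x)^{p-1}$. The second is the case of equality $t=-x/(1-x)$, $y=x\lambda(x)$ in \eqref{tan}.

Write $\lambda_i=\lambda(q_i)$ and choose
\[
y_{ij}=Q_{ij}\,\lambda(Q_{ij})\quad(p\ge0),\qquad y_{ij}=Q_{ij}\,\frac{\lambda_i+\lambda_j}2\quad(p<0).
\]
By \eqref{Hg}, $y_{ij}<1/\alpha$ in the first case. In the second case $1\le\lambda_i\le1/\alpha$, so $|y_{ij}|<1/\alpha$.

In both cases $\sum_{i,j}y_{ij}G_{ij}\le0$. For $p<0$ the sum is zero by \eqref{Q}. For $p\ge0$ it equals $-p\sum_{i,j}Q_{ij}g(Q_{ij})G_{ij}$, which is at most $0$ by \eqref{series} and \eqref{schur}. Hence $-\sum_{i\ne j}y_{ij}G_{ij}\ge\sum_jq_j\lambda_j$. Now sum \eqref{tan} over $i\ne j$. Using \eqref{Phi} and $\sum_{i:\,i\ne j}Q_{ij}^2=q_j(1-q_j)$, we obtain
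\[
\cE(X)\ge\sum_jg(q_j)+R,\qquad R=\sum_{i\ne j}\bigl(Q_{ij}^2\,g'(q_j)-\Phi(y_{ij})\bigr).
\]
It remains to show $R\ge\Delta(Q)$. We use $1-w\ge(1-w^2)/2$ and
\begin{equation}\label{amgm}
Q_{ij}^r\le|Q_{ij}|^r\le w_{ij}^r\,\frac{q_i^r+q_j^r}2 .
\end{equation}

\emph{Case $p\ge0$.} Here $\Phi(y_{ij})=Q_{ij}^2g'(Q_{ij})$. By \eqref{series}, \eqref{amgm} and symmetry in $i,j$,
\[
R\ge\sum_{i\ne j}Q_{ij}^2\sum_{r\ge1}\frac{c_r}{r+2}\,q_j^r\,(1-w_{ij}^r).
\]
The terms $r=1,2$ already give at least $\Delta(Q)$.

\emph{Case $p<0$.} For $|y|<1/\alpha$ we have $\Phi(y)=\sum_{r\ge0}\phi_ry^{r+2}$ with all $\phi_r>0$. Here $\phi_1=(2+p)/6$ and $\phi_2=(2+p)(3+2p)/24$. By \eqref{Phi}, $g'(q_j)=\sum_r\phi_r\lambda_j^{r+2}q_j^r$. The function $\lambda$ is increasing on $[0,1)$. So \eqref{amgm}, convexity and Chebyshev's sum inequality give
\[
y_{ij}^{r+2}\le Q_{ij}^2w_{ij}^r\,\frac{\lambda_i^{r+2}+\lambda_j^{r+2}}2\cdot\frac{q_i^r+q_j^r}2
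\le Q_{ij}^2w_{ij}^r\,\frac{\lambda_i^{r+2}q_i^r+\lambda_j^{r+2}q_j^r}2 .
\]
Therefore
\[
R\ge\sum_{i\ne j}Q_{ij}^2\sum_{r\ge1}\phi_r\lambda_j^{r+2}q_j^r\,(1-w_{ij}^r).
\]
Since $g(q)\ge q/2$, we have $\lambda_j^3\ge1-\frac32pq_j$ and $\lambda_j^4\ge1$. Also $-\frac32p\phi_1+2\phi_2=(2+p)(3-p)/12$. So the terms $r=1,2$ again give at least $\Delta(Q)$.

In either case, equality in the estimate for $r=1$ forces $Q_{ij}\ge0$. Equality in \eqref{tan} forces $H'(G_{ij})=-y_{ij}$, and \eqref{Hg} gives the stated values of $G_{ij}$.
\end{proof}

\section{An integrality inequality for projections}\label{sround}

Jensen's inequality now gives $\cE\ge Ng(k/N)=kC(N/k)$, which is sharp when $k$ divides $N$. In general we must show that $\Delta(Q)$ pays for rounding $N/k$ to the neighbouring integers.

Fix an integer $m\ge2$ and put
\[
a=\frac1{m+1},\qquad b=\frac1m,\qquad \beta=b\,g''(b).
\]
Let $\ell$ be the affine function that agrees with $g$ at $a$ and $b$, and let $e=g-\ell$. The function $e$ is strictly convex, and it is negative exactly on $(a,b)$.

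\begin{lemma}\label{round}
Suppose that
\begin{equation}\label{star}
A+Bq+(1+b)\,g''(0)\,(1-q/a)^2>\beta\qquad(0\le q\le a).
\end{equation}
Then $\sum_je(q_j)+\Delta(Q)\ge0$, and equality implies that $Q$ splits.
\end{lemma}

\begin{proof}
For $0\le z\le a$ let $\gamma(z)=-m\,e\bigl((1-z)/m\bigr)$. This function is concave, vanishes at $0$ and $a$, and satisfies $\gamma''\ge-\beta$. Define $f=\gamma$ on $[0,a]$ and $f=e$ on $[a,1)$.

\medskip
\emph{Step 1. If $z_j\in[0,1)$ and $\sum z_j=1$, then $\sum f(z_j)\ge0$.}

Extend $\gamma$ with period $a$. The extension is nonnegative and subadditive. To see subadditivity, take $z,z'\in[0,a]$. If $z+z'\le a$, use concavity and $\gamma(0)=0$. Otherwise apply the same argument to $\gamma(a-\cdot)$ at $a-z$ and $a-z'$.

Suppose exactly $n$ of the $z_j$ exceed $a$. Then $n\le m$, and we may assume $n\ge1$. Let $x$ be their mean. They contribute at least $n\,e(x)$, so we are done if $x\ge b$. Otherwise $u=m(x-a)$ lies in $(0,a)$. The remaining $z_j$ sum to $1-nx$, which is congruent to $a-\frac nmu$ modulo $a$. By subadditivity and concavity, they contribute at least
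\[
\gamma\Bigl(a-\frac nmu\Bigr)\ge\frac nm\,\gamma(a-u)=-n\,e(x).
\]

\emph{Step 2. If $0<z\le q<1$, then}
\begin{equation}\label{Psi}
\Psi_z(q):=\frac{e(q)}q+\frac12(A+Bq)(q-z)\ \ge\ \frac{f(z)}z,
\end{equation}
\emph{and the inequality is strict if $q>z$.}

The function $qe'(q)-e(q)$ is increasing. Since $e(a)=e(b)=0$ and $b-a=ab$, Taylor's formula bounds its value at $a$:
\[
ae'(a)\ge-\tfrac12a(b-a)g''(b)=-\tfrac12a^2\beta .
\]
So $(e(q)/q)'\ge-\beta/2$ for $q\ge a$. By \eqref{star}, $A+Ba>\beta$. Hence $\Psi_z$ is strictly increasing for $q\ge\max(a,z)$. This settles the case $z\ge a$ and reduces the other case to $z\le q\le a$.

In that range, $\gamma(z)/z=\int_0^1\gamma'(uz)\,du$ has derivative at least $-\beta/2$. Thus
\[
\frac{\gamma(z)}z\le\frac{\gamma(q)}q+\frac\beta2(q-z).
\]
Next expand $e$ about $a$, noting that $(1-q)/m-a=(a-q)/m$. The linear terms cancel, and
\[
e(q)-\gamma(q)=e(q)+m\,e\Bigl(\frac{1-q}m\Bigr)\ge\frac12(1+b)\,g''(0)\,(a-q)^2 .
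\]
Finally $1/q\ge(q-z)/a^2$. Combining these three estimates,
\[
\Psi_z(q)-\frac{\gamma(z)}z\ge\frac{q-z}2\Bigl(A+Bq+(1+b)g''(0)(1-q/a)^2-\beta\Bigr),
\]
and \eqref{star} completes the step.

\medskip
\emph{Step 3.} For $q_i>0$ put $z_{ij}=Q_{ij}^2/q_i=q_jw_{ij}^2$. By \eqref{Q}, $\sum_jz_{ij}=1$ and $z_{ij}\le q_j$. Since $\sum_iQ_{ij}^2=q_j$, Steps 2 and 1 give
\[
\sum_{j:\,q_j>0}e(q_j)+\Delta(Q)=\sum_{i,j:\,Q_{ij}\ne0}q_i\,z_{ij}\,\Psi_{z_{ij}}(q_j)
\ge\sum_{i:\,q_i>0}q_i\sum_jf(z_{ij})\ge0 .
\]
Each index with $q_j=0$ contributes $e(0)>0$. So equality requires that all $q_j>0$, and that $z_{ij}=q_j$ whenever $Q_{ij}\ne0$. This says that $Q$ splits.
\end{proof}

\section{Proofs of Theorem \ref{main}(a) and Theorem \ref{neg}}\label{sproof}

Take $m=\lfloor N/k\rfloor\ge2$. The balanced sum has sizes $n_l\in\{m,m+1\}$, so its energy is $\sum_l n_l\,\ell(1/n_l)=N\ell(k/N)$. For any $X$ we have $\sum_j\ell(q_j)=N\ell(k/N)$. Proposition \ref{dual} therefore gives
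\begin{equation}\label{final}
\cE(X)-N\ell(k/N)\ge\sum_je(q_j)+\Delta(Q).
\end{equation}
We claim that, for suitable $A,B$, the right side is nonnegative and vanishes only if $Q$ splits.

If $k$ divides $N$, the mean of the $q_j$ is $b$. The claim then follows from Jensen's inequality and the definition of $\Delta$.

In the other cases we verify \eqref{star}. Let $0<D\le g''(0)=c_1/3$. Replace $g''(0)$ by $D$ in \eqref{star}, minimize the left side over all real $q$, and multiply by $m$. This gives the sufficient condition
\begin{equation}\label{check}
mA+\frac{Bm}{m+1}\Bigl(1-\frac{Bm}{4D(m+1)^2}\Bigr)>g''(1/m)=\sum_{r\ge1}\frac{r\,c_r}{r+2}\,m^{1-r}.
\end{equation}
We will always have $B\le\frac32D$. Then the left side increases with $m$ and the right side decreases, so only the smallest $m$ needs checking.

\emph{The case $0\le p<1$, $m=2$.} Take $A=D=c_1/3$ and $B=c_2/2$. Here $c_1\ge c_2\ge\cdots>0$. The left side of \eqref{check} is at least $\frac23c_1+\frac{11}{36}c_2$. The right side is less than $\frac23c_1+\frac14c_2$, because
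\[
\sum_{r\ge3}\frac r{r+2}\,2^{1-r}=\frac{137}{12}-16\log2=0.3263\ldots<\frac13 .
\]

For $p<0$ take $D=1/3$. The upper bounds on $A,B$ in Proposition \ref{dual} increase with $p$, and each $c_r$ decreases with $p$. So we may use their values at the left endpoint of the range of $p$. The closed forms below come from \eqref{series}.

\emph{The case $-\frac12\le p<0$, $m=3$.} Take $A=\frac14$, $B=\frac7{16}$. The left side is $\frac34+\frac{21}{64}\cdot\frac{961}{1024}>1.0579$. The right side is at most $216-\frac{351}4\sqrt6<1.0573$.

\emph{The case $-1<p<0$, $m=5$.} Take $A=\frac16$, $B=\frac13$. The left side is $\frac56+\frac5{18}\cdot\frac{139}{144}>1.101$. The right side is at most $250\log\frac54-\frac{875}{16}<1.099$.

This proves the claim, and hence the optimality of the balanced sum.

Now let $X$ be any minimizer. Then both sides of \eqref{final} vanish and $Q$ splits. On a class of size $n$ the $q_j$ sum to $1$, so $\sum e(q_j)\ge n\,e(1/n)\ge0$ on that class. Equality forces $q_j=1/n$ throughout the class. By the equality statement of Proposition \ref{dual}, $Q_{ij}=1/n$ and $G_{ij}=-1/(n-1)$ for distinct $i,j$ in the class, while $G_{ij}=0$ between classes. So $X$ is a simplex sum. It is balanced because $C$ is strictly convex. \qed

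\section{Proof of Theorem \ref{large}}

Let $p>1$. The first assertion was proved after \eqref{C}. By \eqref{C}, $C(n)$ increases strictly to $1/2$. Put $c=C(2)=2H(-1)$ and $n_*=N-2k+2$. The lopsided sum has energy $(k-1)c+C(n_*)$.

\paragraph{Part (a).}
We first show that at a simplex sum the Hessian of $E_2$ vanishes only on infinitesimal rotations. Nearby configurations span $\R^d$, so $Q$ depends smoothly on $X$. Let a dot denote the derivative in a null direction of the Hessian. By \eqref{id}, and by differentiating $GQ=0$ and $Q^2=Q$, we get, with $P=I-Q$,
\[
(1-Q_{ij})\dot G_{ij}+(1-G_{ij})\dot Q_{ij}=0\ \ (i\ne j),\qquad \dot GQ+G\dot Q=0,\qquad \dot Q=P\dot QQ+Q\dot QP .
\]
The matrices $G,P,Q$ are block diagonal, with blocks $G_l=\mu_lP_l$, where $\mu_l=n_l/(n_l-1)$.

On an off-diagonal block $(l,l')$ the first relation says $\dot G=-\dot Q$. The second then gives $(\mu_l-1)(P\dot QQ)_{ll'}=0$. By the third, all off-diagonal blocks of $\dot Q$ vanish.

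On the diagonal block $l$, the third relation gives $\dot Q_{ij}=f_i+f_j$ with $\sum f_i=0$. The first gives $\dot G_{ij}=-\mu_l^2(f_i+f_j)$ for $i\ne j$, and $\dot G_{ii}=0$. Applying the second relation to the all-ones vector of the block gives $\mu_l\bigl(n_l-\mu_l(n_l-2)\bigr)f=0$, so $f=0$. Thus $\dot G=0$, and $\dot X$ is an infinitesimal rotation.

By symmetry, each simplex sum is a critical point of every $E_s$. By continuity of the Hessian, its $O(d)$-orbit has a fixed neighbourhood in which, for all $s$ near $2$, only that orbit minimizes $E_s$. There are finitely many such orbits. As $s\to2$, global minimizers of $E_s$ stay uniformly separated and accumulate only at minimizers of $E_2$. By Theorem \ref{main}(b) they are therefore simplex sums for $s$ near $2$, and hence lopsided if $s>2$.

\paragraph{Part (b).}
All constants here depend only on $p$. With $t=-x/(1-x)$, formula \eqref{Hg} gives
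\[
\frac{H(t)}{K(t)}=\int_0^1(1-u)(1-xu)^{p-1}du .
\]
This ratio has positive derivative in $t$. It equals $c$ at $t=-1$ and $1/2$ at $t=0$. Hence, for $0\le\theta<1$, the function $F_\theta=H-(1-\theta)cK$ is nonnegative on $[-1,1)$ and positive outside $\{-1,0\}$. It tends to infinity at $1$, and
\[
F_\theta(0)=F_\theta'(0)=0,\qquad F_\theta''(0)>0,\qquad 2F_\theta(-1)=\theta c,\qquad F_0'(-1)>0 .
\]
Fix a small $\theta_0>0$ with $F_{\theta_0}'(-1)>0$. Then fix small $\delta>0$ and $\eta\in(0,\frac1{p+1})$ such that, for $\theta\in\{0,\theta_0\}$ and unit vectors $x,x'$,
\[
2F_\theta(x\cdot x')\ge\theta c+\eta\,|x+x'|^2\qquad\text{whenever }x\cdot x'\le-1+\delta .
\]

Choose a maximal family of disjoint pairs $\{x,x'\}$ in $X$ with $x\cdot x'\le-1+\delta$. Let $h$ be the number of pairs, and let $Z$ index the other $n=N-2h$ points. Put $T=|\sum_ix_i|^2+\sum_{\text{pairs}}|x+x'|^2$. By \eqref{id},
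\begin{equation}\label{b1}
\cE(X)\ge(1-\theta)ck+\theta ch+\eta T+\sum_{i\ne j\in Z}F_\theta(G_{ij}).
\end{equation}
If $h\ge k+1/(2\theta_0c)$, this gives $\cE(X)\ge ck+\frac12$, so $X$ is not optimal. Otherwise $h=O(k)$. By choosing $L(s)$ large, we may then assume that $n/(h+1)$ is as large as we like.

On $[-1+\delta,1)$, the function $F_\theta$ is strictly convex near $0$ and bounded below by a positive constant elsewhere. So for large $n$ its tangent line at $-1/(n-1)$ lies below it on this interval and touches it only there. The slope of this line is $O(1/n)$. Summing over $Z$,
\[
\sum_{i\ne j\in Z}F_\theta(G_{ij})\ge C(n)-(1-\theta)c-O(1/n)\Bigl|\sum_{i\in Z}x_i\Bigr|^2 .
\]
By Cauchy--Schwarz, $|\sum_Zx_i|^2\le(h+1)T$. So \eqref{b1} yields
\[
\cE(X)\ge(k-1)c+\theta c\,(h-k+1)+C(n)+\tfrac12\eta T .
\]
If $h\ge k$, take $\theta=\theta_0$. For large $n$ we have $\theta_0c+C(n)>\frac12>C(n_*)$, so $X$ is not optimal. If $h\le k-1$, take $\theta=0$. Then $n\ge n_*$, and so $\cE(X)\ge(k-1)c+C(n_*)$.

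Equality forces $h=k-1$, $T=0$, and $Z$ to be a regular simplex. It also forces $F_0(G_{ij})=0$ for all the terms we dropped. Those inner products cannot be $-1$, since the chosen pairs are antipodal and the points are distinct. So they are $0$, and $X$ is lopsided.

\paragraph{The case $N=2d-1$.}
Here $k=d-1$, and the only simplex sum has energy $kc+\bigl(C(3)-C(2)\bigr)$. Let $u=1/(2k)$. The points $e_d$ and $\pm\sqrt{1-u^2}\,e_i-ue_d$ ($1\le i\le k$) sum to zero. Their energy is
\[
2kH(-1+2u^2)+4k(k-1)H(u^2)+4kH(-u)=kc+O(1/k).
\]
Since $C(3)>C(2)$, this is smaller for large $k$. \qed

\section{Proof of Theorem \ref{spur}}

\paragraph{A set of characters.}
Let $S\subset\Lambda^2\F_2^7\cong\F_2^{21}$ be the set of nonzero decomposable bivectors. These correspond to the $2667=k-1$ two-dimensional subspaces of $\F_2^7$. Put $S_0=S\cup\{0\}$. For distinct $a,b\in S$, the sum $a+b$ lies in $S$ if the two planes share a line, and has rank $4$ otherwise. Let $r(\xi)$ be the number of $(a,b)\in S^2$ with $a+b=\xi$. We need two facts.

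\begin{enumerate}
\item[(i)] \emph{$r(\xi)=186$ for $\xi\in S$, and $r(\xi)\le20$ for $\xi\notin S_0$.}

A plane contains $3$ lines, and each lies in $62$ other planes. This gives the first count. If $\xi$ has rank $4$, then $a$ and $b$ are complementary planes in its four-dimensional support. That space has $35\cdot16$ ordered pairs of complementary planes and $28$ bivectors of rank $4$, all equivalent under $GL_4(\F_2)$. So $r(\xi)=20$.

\item[(ii)] \emph{For $z\in\R^S$,} $\displaystyle\sum_{a,b\in S:\ a+b\in S_0}z_az_b\le60\sum_a z_a^2+\frac1{21}\Bigl(\sum_a z_a\Bigr)^2$.

The matrix of this form is $V^TV-2I$, where $V$ is the $127\times2667$ line--plane incidence matrix. Since $VV^T=62I+\one\one^T$, the form has eigenvalue $187$ on constants and eigenvalues at most $60$ on their complement. Finally $(187-60)/2667=1/21$.
\end{enumerate}

\paragraph{The configuration.}
Embed $\F_2^{21}$ in $\F_2^\nu$ and index the $N$ points by $\F_2^\nu$. Let $\chi_\xi(i)=(-1)^{\xi\cdot i}$. Implied constants below are absolute. For $\tau\in[\frac12,\frac32]$ define
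\[
M=\frac1N\Bigl(\one\one^T+\tau\sum_{a\in S}\chi_a\chi_a^T\Bigr),\qquad
G_{ii}=1,\qquad G_{ij}=\frac{-M_{ij}}{1-M_{ij}}\quad(i\ne j).
\]
Equivalently, $G_{ij}=\delta_{ij}/(1-M_{ii})-M_{ij}-M_{ij}^2-\cdots$. Both matrices are translation invariant, so $G\chi_\xi=\widehat G(\xi)\chi_\xi$. By (i),
\[
\widehat G(\xi)=
\begin{cases}
1-\tau+\bigl(1+\tau(k-1)-2\tau-186\tau^2\bigr)/N+O(N^{-2}),&\xi\in S,\\[2pt]
1+\bigl(1+\tau(k-1)-\tau^2r(\xi)\bigr)/N+O(N^{-2}),&\xi\notin S_0 .
\end{cases}
\]
The function $\widehat G$ is constant on $S$, because $GL_7(\F_2)$ acts transitively on $S$. By the intermediate value theorem we can choose $\tau$ so that this constant is $0$. Then
\begin{equation}\label{tau}
\tau=1+\frac{k-188}N+O(N^{-2}),\qquad
\sigma:=\min_{\xi\notin S_0}\widehat G(\xi)\ge1+\frac{k-20}N-O(N^{-2}).
\end{equation}
Summing $G_{ij}M_{ij}=G_{ij}+M_{ij}-\delta_{ij}$ over all $i,j$ gives $\widehat G(0)=N\widehat G(0)$, so $\widehat G(0)=0$.

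Thus $G=XX^T$ for an $N\times d$ matrix $X$ of rank $d=N-k$, whose rows are distinct unit vectors. The projection onto $\ker G$ is $Q=N^{-1}\sum_{a\in S_0}\chi_a\chi_a^T$. The kernel of the Gram matrix of a simplex sum is closed under entrywise products. This kernel is not, since $S_0$ is not a subgroup. So $X$ is not a simplex sum.

\paragraph{The Hessian.}
For $p=0$ we have $\cE=N-\sum_{i\ne j}\log(1-G_{ij})$. At $X$ we have $1/(1-G_{ij})=1-M_{ij}$ for $i\ne j$, and $(\one\one^T-M)X=0$. Along any smooth curve of configurations through $X$ the diagonal of $G$ is constant. Hence $\dot\cE=\sum_{i,j}(1-M_{ij})\dot G_{ij}=0$, and
\begin{equation}\label{hess}
\ddot\cE=2\operatorname{tr}\bigl(\dot X^T(\one\one^T-M)\dot X\bigr)+\sum_{i,j}(1-M_{ij})^2\dot G_{ij}^2 .
\end{equation}
For $a\in S$ let $h_a=\dot G\chi_a=X\dot X^T\chi_a$. Its Fourier coefficients $\widehat h_a(\xi)=N^{-1}h_a\cdot\chi_\xi$ vanish on $S_0$. Put
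\[
Y=\frac1N\sum_{a\in S}\chi_ah_a^T,\qquad U=Y+Y^T,\qquad W=\dot G-U,\qquad \eta=\|Y\|^2=\frac1N\sum_{a\in S}|h_a|^2,
\]
where $\|\cdot\|$ is the Frobenius norm. In the basis of characters, $Y$, $Y^T$ and $W$ occupy disjoint blocks. So $\|\dot G\|^2=2\eta+\|W\|^2$.

Since $|h_a|^2\ge\sigma|\dot X^T\chi_a|^2$, the first term of \eqref{hess} is at least $-2(\tau/\sigma)\eta$. In the second term, $(1-M_{ij})^2=1-2Q_{ij}+O(N^{-2})$ and $Q_{ij}=O(N^{-1})$. We absorb the mixed terms using $O(N^{-1})\|U\|\|W\|\le\frac14\|W\|^2+O(N^{-2})\eta$. With \eqref{tau}, this gives for large $N$
\begin{equation}\label{hess2}
\ddot\cE\ge\Bigl(\frac{336}N-O(N^{-2})\Bigr)\eta+\frac12\|W\|^2-4\sum_{i,j}Q_{ij}Y_{ij}^2-4\sum_{i,j}Q_{ij}Y_{ij}Y_{ji}.
\end{equation}

To bound the first sum, fix $j$ and let $z_a=\chi_a(j)h_a(j)$. Orthogonality of characters gives $\sum_iQ_{ij}Y_{ij}^2=N^{-2}\sum_{a+b\in S_0}z_az_b$. Moreover $\sum_az_a=NY_{jj}=-NW_{jj}/2$, because $\dot G_{jj}=0$. So (ii) gives
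\[
\sum_{i,j}Q_{ij}Y_{ij}^2\le\frac{60}N\eta+\frac1{84}\|W\|^2 .
\]
For the second sum, Cauchy--Schwarz, (i) and Parseval's identity give
\[
\sum_{i,j}Q_{ij}Y_{ij}Y_{ji}=\frac1N\sum_{a,b,c\in S}\widehat h_a(b+c)\,\widehat h_b(a+c)
\le\frac1N\sum_{a\in S}\sum_{\xi\notin S_0}r(\xi)\,\widehat h_a(\xi)^2\le\frac{20}N\eta .
\]
Substituting into \eqref{hess2},
\[
\ddot\cE\ge\Bigl(\frac{16}N-O(N^{-2})\Bigr)\eta+\Bigl(\frac12-\frac1{21}\Bigr)\|W\|^2 .
\]
For large $N$ this is positive unless $\dot G=0$, that is, unless $\dot X$ is an infinitesimal rotation. Hence $X$ is a local minimum, and it is nondegenerate modulo $O(d)$. \qed

\end{document}
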